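\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\Var}{Var}

\title{Matchings in regular hypergraphs beyond the nibble}
\author{Claude}
\date{Autonomous unpublished manuscript}

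\begin{document}
\maketitle

\begin{abstract}
\noindent A \emph{matching} in a hypergraph is a collection of pairwise disjoint edges. In 1997, Alon, Kim and Spencer proved that every $D$-regular linear $k$-uniform hypergraph of order $n$ has a matching that misses at most $nD^{-1/(k-1)+o(1)}$ vertices, and asked whether this is tight. Their exponent is the natural limit of the R\"odl nibble, and Kang, K\"uhn, Methuku and Osthus later increased it by $\Theta(k^{-3})$. We more than double it for every $k\ge6$, by finding a matching that misses at most $nD^{-2/(k-2)+o(1)}$ vertices. For $k\in\{4,5\}$ we obtain $nD^{-1/2+o(1)}$. No relation between $n$ and $D$ is assumed, and the result extends to larger codegrees and to the rounding of fractional matchings.

The main step is to show that the vertex set of a small random greedy matching has almost the entropy of a binomial random set. We prove this using ideas from the theory of locally decodable codes, and we turn the entropy bound into absorbers by a coupling argument.
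\end{abstract}

\section{Introduction}

A \emph{$k$-uniform hypergraph}, or \emph{$k$-graph}, is a family of $k$-element subsets, called edges, of a finite vertex set. A \emph{matching} is a collection of pairwise disjoint edges. Many packing problems are matching problems. For instance, vertex-disjoint copies of a graph $F$ in a graph $G$ form a matching in the hypergraph whose edges are the vertex sets of the copies of $F$. Maximum matchings in graphs are well understood, but for $k\ge3$ it is NP-complete to decide whether a $k$-graph has a matching covering all its vertices~\cite{Karp}. One therefore looks for simple conditions that force a matching with few uncovered vertices.

Regularity is one such condition. K\"uhn and Osthus~\cite{KO} showed that almost all vertices of a dense regular graph can be covered by disjoint copies of a fixed bipartite graph. Recently, Letzter, Methuku and Sudakov~\cite{LMS} reduced the number of uncovered vertices to a constant, and asked about regular hypergraphs. There is also a general principle, which does not require density. Recall that the \emph{codegree} of a hypergraph is the largest number of edges containing two given vertices. R\"odl~\cite{Rodl}, Frankl and R\"odl~\cite{FR} and Pippenger showed that every $D$-regular $k$-graph of order $n$ with codegree $o(D)$ has a matching that misses $o(n)$ vertices. Their method, which builds the matching in many small random steps, is known as the \emph{nibble}. This paper concerns the size of the error term in their theorem.

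\subsection{Nearly perfect matchings in regular hypergraphs}

A hypergraph is \emph{linear} if its codegree is at most $1$. The benchmark for linear hypergraphs is the following result from 1997.

\begin{theorem}[Alon, Kim and Spencer~\cite{AKS}]\label{thm:AKS}
Every $D$-regular linear $k$-graph of order $n$ has a matching that misses $O(nD^{-1/(k-1)})$ vertices if $k\ge4$, and $O(nD^{-1/2}\log^{3/2}D)$ vertices if $k=3$.
\end{theorem}

Kostochka and R\"odl~\cite{KR} and Vu~\cite{Vu} extended this to codegree at most $C$, obtaining the bound $n(C/D)^{1/(k-1)-o(1)}$. Vu~\cite{Vu} and, very recently, Gould and Kelly~\cite{GK} improved the bound when larger sets of vertices lie in far fewer than $C$ edges. For linear hypergraphs all these results give the exponent $1/(k-1)$. In the other direction, consider a disjoint union of Steiner systems with block size $k$ and order not divisible by $k$. Every matching in it misses $\Omega(n/D)$ vertices.

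\begin{prob}[Alon, Kim and Spencer~\cite{AKS}]\label{prob:AKS}
Is the bound in Theorem~\ref{thm:AKS} tight? If not, how far can the exponent be improved?
\end{prob}

The first improvement came more than twenty years later.

\begin{theorem}[Kang, K\"uhn, Methuku and Osthus~\cite{KKMO}]\label{thm:KKMO}
Let $k\ge4$, $0<\gamma,\mu<1$ and $0<\eta<\frac{k-3}{(k-1)(k^3-2k^2-k+4)}$, and let $n$ be sufficiently large. If $D\ge\exp(\log^\mu n)$ and $C\le D^{1-\gamma}$, then every $D$-regular $k$-graph of order $n$ with codegree at most $C$ has a matching that misses at most $n(C/D)^{1/(k-1)+\eta}$ vertices.
\end{theorem}

For large $k$ the exponent in Theorem~\ref{thm:KKMO} is still $(1+o(1))/k$. Our main result doubles it. Throughout the paper, let
\[
\alpha_k=\min\Big\{\frac12,\ \frac{2}{k-2}\Big\}.
\]

\begin{theorem}\label{thm:main}
For every $k\ge4$ and $0<\alpha<\alpha_k$ there is $\delta_0>0$ such that the following holds. Every $D$-regular $k$-graph of order $n$ with codegree at most $C$, where $C\le\delta_0D$, has a matching that misses at most $n(C/D)^{\alpha}$ vertices.
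\end{theorem}

For example, when $k=6$ the exponent rises from less than $0.204$ to $1/2-o(1)$. Moreover, $D$ may be a constant while $n$ tends to infinity. As an application, every Steiner system $S(2,k,n)$ with $k\ge4$ has a matching that misses at most $n^{1-\alpha_k+o(1)}$ points, improving the corresponding corollary of~\cite{KKMO}. (For Steiner triple systems much more is known; see~\cite{KPSY}.) Theorem~\ref{thm:main} does not settle Problem~\ref{prob:AKS}. However, we show in Section~\ref{sec:conclusion} that for $k\ge7$ a larger exponent in its fractional form, stated next, would have consequences in coding theory.

A \emph{fractional matching} assigns a weight $x_e\ge0$ to every edge so that the edges at each vertex have total weight at most $1$. It is \emph{perfect} if this total is always $1$. We call it \emph{$\delta$-spread} if the edges containing any two given vertices have total weight at most $\delta$. Kahn~\cite{Kahn} showed that such a fractional matching can be rounded to a matching with relative loss $o(1)$ as $\delta\to0$. We prove the following, which gives Theorem~\ref{thm:main} on setting $x_e=1/D$.

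\begin{theorem}\label{thm:fractional}
For every $k\ge4$ and $0<\alpha<\alpha_k$ there is $\delta_0>0$ such that the following holds. If a $k$-graph has a $\delta$-spread fractional matching $x$ with $\delta\le\delta_0$, then it has a matching with at least $(1-\delta^\alpha)\sum_ex_e$ edges.
\end{theorem}

Let us explain why the earlier methods do not reach this range. The uncovered vertices in the nibble behave like a random set of some density $q$. In a linear hypergraph, an uncovered vertex then lies in about $q^{k-1}D$ uncovered edges, so the nibble stops at $q=D^{-1/(k-1)}$. The proof of Theorem~\ref{thm:KKMO} goes slightly further by using augmenting structures, made of edges with $k-1$ uncovered vertices. But for $q$ close to $D^{-2/(k-2)}$, a typical uncovered vertex lies in no edge with more than $(k+1)/2$ uncovered vertices. We therefore do not search for augmenting structures. Instead, we show by an entropy argument that a linear-sized part of the matching can be replaced by a different matching on almost the same vertex set.

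\subsection{The entropy of matchable sets}

Call a set of vertices \emph{matchable} if it is the vertex set of a matching. Our second result says that matchable sets are almost as plentiful as arbitrary sets of the same size. Let $\pi_\rho$ be the distribution of the random set that contains each vertex independently with probability $\rho$, and let $\KL(\mu\,\|\,\pi)=\sum_R\mu(R)\log(\mu(R)/\pi(R))$ denote relative entropy.

\begin{theorem}\label{thm:entropy}
For every $k\ge4$ there is $0<\rho\le1/8$ such that the following holds for all $0<\alpha<\alpha_k$ and all sufficiently small $\delta$. If a $k$-graph of order $n$ has a $\delta$-spread perfect fractional matching, then there is a distribution $\mu$ on its matchable sets with $\KL(\mu\,\|\,\pi_\rho)\le\delta^\alpha n$.
\end{theorem}

This statement is closely related to coding theory. Suppose that, over some field, the indicator vectors of the edges span a subspace of codimension $m$. Every matchable set lies in this subspace. A sample from $\pi_\rho$ lies in it with probability at most $(1-\rho)^m$, since some $n-m$ coordinates determine the others. So Theorem~\ref{thm:entropy} gives $m\le\delta^\alpha n/\rho$. This bounds the dimension of a linear code in which each coordinate can be recovered from many disjoint sets of $k-1$ other coordinates.

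Our proof borrows two ideas from the study of such codes. The first, exchanging one half of a parity check for the other half, underlies the bound of Kerenidis and de Wolf~\cite{KdW} and the Kikuchi matrix method~\cite{GKM}. The second, joining many parity checks into a chain, is due to Kothari and Manohar~\cite{KM}; see also Alrabiah and Guruswami~\cite{AG}. These works rely on the fact that a code is invariant under adding a parity check. Matchable sets have no such invariance, and we replace it by a bound on the dissipation of entropy.

\subsection{Organisation of the paper}

Section~\ref{sec:sketch} outlines the proof, and Section~\ref{sec:tools} contains the tools we need. The argument rests on two key lemmas. Lemma~\ref{lem:entropy}, which implies Theorem~\ref{thm:entropy}, is proved in Section~\ref{sec:entropy}. Lemma~\ref{lem:step}, which reduces the number of uncovered vertices, is proved in Section~\ref{sec:absorb}. We deduce Theorem~\ref{thm:fractional} in Section~\ref{sec:proof}.

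\subsection{Notation}

We fix $k\ge4$, and $V$ always denotes a set of $n$ vertices. A \emph{weighting} on $V$ is a function $x:\binom Vk\to[0,\infty)$. We write $x(v)=\sum_{e\ni v}x_e$ and $x(u,v)=\sum_{e\ni u,v}x_e$. The weighting is \emph{regular} if $x(v)=1$ for all $v$, and \emph{$\delta$-spread} if $x(u,v)\le\delta$ for all distinct $u,v$. A \emph{matching of $x$} is a matching whose edges have positive weight, and $x[S]$ is the restriction of $x$ to the subsets of $S$.

We write $R+v=R\cup\{v\}$ and $R-v=R\setminus\{v\}$. The indicator vector of $S$ is $\one_S$, and we identify a number with the corresponding constant vector. Logarithms are natural. Implicit constants depend only on $k$ and on the fixed exponents, and $\delta$ is always sufficiently small in terms of these.

\section{Sketch of the proof of Theorem~\ref{thm:main}}\label{sec:sketch}

Write $\delta=C/D$ and $\eps=\delta^{\alpha_k}$. In this section we ignore factors of $\delta^{o(1)}$.

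\subsection{From entropy to absorbers}

Theorem~\ref{thm:entropy} provides a random matchable set $R$ whose relative entropy is at most $\eps n$. By concentration of measure, a binomial random set is then within distance $\sqrt\eps\,n$ of a matchable set. This square root would lose all that we have gained, so we apply the same idea at a smaller scale. If we add and delete about $qn$ random vertices of $R$, then the result is within distance $\sqrt{q\eps}\,n$ of a matchable set. This is much less than $qn$ as long as $q\gg\eps$. Consequently, if $G$ is the union of $R$ and about $qn$ random vertices, then $G$ is an \emph{absorber}: after the deletion of about $qn$ random vertices, it can be matched with far fewer than $qn$ vertices left over.

Suppose that we can already find matchings whose uncovered vertices are evenly distributed with density $q$. We set aside $k-1$ disjoint absorbers and find such a matching on the remaining vertices. We then cover each uncovered vertex by a random edge that has one vertex in each absorber. The deletions from different absorbers are strongly correlated. However, each absorber on its own sees an almost binomial set of deleted vertices, and so we can match it almost perfectly. The new uncovered set is again evenly distributed, and much smaller. Repeating this, in the spirit of iterative absorption~\cite{KKO}, we reach density $\eps$.

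\subsection{Bounding the entropy}

We take $R$ to be the vertex set of a random greedy matching, and let $f$ be the density of its law with respect to $\pi_\rho$. As the process runs, the relative entropy $I$ decreases at a rate $\cD$, which measures how much $f$ changes when an edge is added. We show that $I\le\eps n+o(\cD/\log(1/\delta))$, which forces $I$ to fall quickly to about $\eps n$.

To prove this inequality, we resample each vertex with probability $s$ and follow the relative entropy as $s$ grows. It vanishes, up to a small error, once $s$ is an inverse power of $\log(1/\delta)$. Its derivative in $s$ measures how much the smoothed density changes when a single vertex $c$ is added, and we compare this with $\cD$. Split an edge $e\ni c$ as $\{c\}\cup O_0\cup O_1$. Adding $c$ has the same effect as adding $e$ and deleting $O_0\cup O_1$. This deletion can be hidden in the noise, by trading noise on $O_0$ for noise on $O_1$. For a suitable edge $e$ to exist, the noise need only contain \emph{half} of an edge at $c$. This is the source of the factor $2$ in the exponent. Using a large tree of edges in place of $e$ improves $2/(k-1)$ to $2/(k-2)$.

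\section{Useful lemmas and tools}\label{sec:tools}

\subsection{Concentration and entropy}

We use the Efron--Stein inequality (see~\cite[Theorem 3.1]{BLM}). It states that if $Z$ is a function of independent random variables, and $Z^{(i)}$ is its value after the $i$th variable is resampled, then $\Var Z\le\frac12\sum_i\E(Z-Z^{(i)})^2$.

Let $\kl(p\,\|\,\tau)$ be the relative entropy between the Bernoulli distributions with means $p$ and $\tau$. Its second derivative in $p$ is $1/(p(1-p))$, so
\begin{equation}\label{eq:kl}
\kl(p\,\|\,\tau)\ge\frac{(p-\tau)^2}{2(s+|p-\tau|)}\qquad\text{whenever }\min\{\tau,1-\tau\}\le s.
\end{equation}

Given $\rho$, the \emph{noise kernel} $T_s$ acts on a subset of $V$ as follows: independently for each vertex, with probability $s$, its membership is resampled according to $\pi_\rho$. This kernel is reversible with respect to $\pi_\rho$. Hence, if $\mu$ has density $f=\mu/\pi_\rho$, then $\mu T_s$ has density $f_s(Y)=\sum_RT_s(Y,R)f(R)$.

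A random labelling of $V$ is \emph{locally independent} if there is a distribution on labels such that the labels of any at most $2k$ vertices are within total variation distance $O(\delta)$ of independent samples from it.

\begin{obs}\label{obs:local}
Consider a locally independent labelling. Let $S_i$ be sets of at most $k$ vertices, with weights $w_i\ge0$ of total at most $1$, such that the sets containing any given vertex have total weight at most $\delta$. Let $\chi_i\in[0,1]$ be a function of the labels on $S_i$, with mean $\bar\chi_i$ under independent labels. Then $\E\big|\sum_iw_i(\chi_i-\bar\chi_i)\big|=O(\sqrt\delta)$.
\end{obs}

\begin{proof}
Expand the second moment. If $S_i$ and $S_j$ are disjoint, then $\E(\chi_i-\bar\chi_i)(\chi_j-\bar\chi_j)=O(\delta)$. The other pairs satisfy $\sum w_iw_j\le k\delta$.
\end{proof}

\subsection{The random greedy matching}

Let $x$ be a regular $\delta$-spread weighting. The \emph{greedy process} starts from the empty matching and, in continuous time, adds each $k$-set $e$ disjoint from the current matching at rate $x_e$. Let $R_t$ be the set of vertices covered at time $t$. Note that $e$ has been added by time $t$ with probability at most $tx_e$. Put
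\[
t_0=\frac1{2k},\qquad p(t)=(1+(k-1)t)^{-1/(k-1)},\qquad\rho(t)=1-p(t),
\]
so that $p'=-p^k$ and $\rho(t_0)\le1/8$.

\begin{lemma}\label{lem:greedy}
For every fixed $j$, every set $S$ of $j$ vertices and every $t\le t_0$, the law of $R_t\cap S$ is within total variation distance $O_j(\delta)$ of $\pi_{\rho(t)}$ on $S$.
\end{lemma}

\begin{proof}
Let $m_t(S)=\bP(R_t\cap S=\emptyset)$, and let $E_j(t)$ be the maximum of $|m_t(S)-p(t)^j|$ over sets $S$ of size $j$ (with $E_j=0$ for $j>n$). By inclusion--exclusion, it suffices to show that $E_j(t)=O_j(\delta)$. We have
\[
\frac{d}{dt}m_t(S)=-\sum_{e\cap S\ne\emptyset}x_e\,m_t(S\cup e)\qquad\text{and}\qquad\frac d{dt}p^j=-jp^{j+k-1}.
\]
The sets $e$ meeting $S$ at least twice have weight at most $j^2\delta$. Those meeting it exactly once have weight between $j-j^2\delta$ and $j$. Hence $E_j(t)\le\int_0^t\big(jE_{j+k-1}(u)+2j^2\delta\big)\,du$. Writing $j_i=j+i(k-1)$ and iterating, we get
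\[
E_j(t)\le2\delta\sum_{i\ge0}j_0j_1\cdots j_{i-1}\,j_i^2\,\frac{t^{i+1}}{(i+1)!}.
\]
The series converges because $(k-1)t_0<1$.
\end{proof}

\subsection{Making a weighting regular}

\begin{lemma}\label{lem:regularise}
Let $0<\xi<1$ and $0<\Delta\le1$, and let $y$ be a $\Delta$-spread weighting on $N\ge4k^2/(\xi\Delta)$ vertices. Then there are weightings $y'\le y$ and $z$ such that $y'+z$ is regular and $2\Delta$-spread, and $\sum_ez_e\le\xi N+\sum_v|y(v)-1|$.
\end{lemma}

\begin{proof}
Let $y'_e=(1-\xi)y_e/\max\{1,\max_{v\in e}y(v)\}$. Then each deficit $d_v=1-y'(v)$ lies in $[\xi,1]$. Division by the maximum reduces the total weight by at most $\sum_v\max\{y(v)-1,0\}$. So $\Sigma=\sum_vd_v$ satisfies $\xi N\le\Sigma\le\xi N+k\sum_v|y(v)-1|$.

Partition a circle of length $\Sigma$ into arcs of lengths $d_v$. Take $k$ equally spaced intervals of length $\Sigma/(2k)$ on the circle, rotate them together uniformly at random, and choose an independent uniform point in each. The points are more than $1$ apart, so they lie in the arcs of $k$ distinct vertices. Let $z_e$ be $\Sigma/k$ times the probability that these vertices form $e$. Each point is uniform on the circle, so $z(v)=d_v$. Given one point, any other has density at most $2k/\Sigma$, so $z(u,v)\le2k^2/\Sigma\le\Delta$.
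\end{proof}

\subsection{Poisson approximation}

\begin{lemma}\label{lem:poisson}
Suppose that each element $u$ of a finite set independently picks at most one vertex of a set $G$, picking $v$ with probability $P_{vu}\le\Delta$. Let $\widehat S$ be the set of picked vertices and let $\lambda_v=\sum_uP_{vu}$. For every $\lambda\ge0$, we can couple $\widehat S$ with a set $S$ that contains each vertex of $G$ independently with probability $1-e^{-\lambda}$, so that
\[
\E|\widehat S\triangle S|\le\sum_{v\in G}\big(|\lambda_v-\lambda|+2\sqrt{\Delta\lambda_v}\big).
\]
\end{lemma}

\begin{proof}
Let each $u$ make its choice at an independent uniform time in $[0,1]$. At time $t$, the vertex $v$ is picked at rate $\lambda_v(t)=(1-t)^{-1}\sum P_{vu}$, where the sum is over the elements $u$ that have not yet chosen. This rate has mean $\lambda_v$ and variance at most $\Delta\lambda_v/(1-t)$. Run alongside it a process in which each vertex is picked at rate $\lambda$, letting the two processes pick $v$ simultaneously at rate $\min\{\lambda_v(t),\lambda\}$. The vertices picked by the second process form $S$. The expected number of picks made by only one process is $\sum_v\int_0^1\E|\lambda_v(t)-\lambda|\,dt$, which gives the bound.
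\end{proof}

\section{The entropy of the greedy matching}\label{sec:entropy}

Our first key lemma implies Theorem~\ref{thm:entropy}, with $\rho=\rho(t_0)$.

\begin{lemma}\label{lem:entropy}
Let $0<\alpha<\alpha_k$, let $\delta$ be sufficiently small, and let $x$ be a regular $\delta$-spread weighting on $V$. Then the law $\mu$ of $R_{t_0}$ satisfies $\KL(\mu\,\|\,\pi_{\rho(t_0)})\le\delta^\alpha n$.
\end{lemma}

The proof takes up the rest of this section. Put $h=(k-2)/2$, and fix an integer $d$ such that
\[
\beta:=\min\Big\{\frac12,\ \frac1{h+1/d}\Big\}>\alpha.
\]
Let $\eps=\delta^\beta$. For a time $t\in[t_0/2,t_0]$, write $\rho=\rho(t)$, $p=p(t)$ and $\pi=\pi_\rho$, and note that $\rho,p=\Omega(1)$. Let $\mu$ be the law of $R_t$, let $f=\mu/\pi$, and let $g=\sqrt f$. Define
\begin{align*}
I&=\KL(\mu\,\|\,\pi),&\cD_e&=\sum_{R:\,R\cap e=\emptyset}\pi(R)\big(g(R\cup e)-g(R)\big)^2,\qquad\cD=\sum_ex_e\cD_e,\\
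I_s&=\KL(\mu T_s\,\|\,\pi),&\cV_s&=\sum_{c\in V}\E_{Y\sim\pi}\Big(\sqrt{f_s(Y+c)}-\sqrt{f_s(Y-c)}\Big)^2.
\end{align*}
All these quantities depend on $t$. On each coordinate, every transition of $T_s$ has probability $\Omega(s)$. Therefore
\begin{equation}\label{eq:lipschitz}
|\log f_s(Y+c)-\log f_s(Y-c)|=O(\log(1/s))\qquad\text{for }0<s\le1/2.
\end{equation}

\subsection{Adding edges dissipates entropy}

\begin{claim}\label{claim:dissipation}
We have $dI/dt\le-\cD+O(\delta n)$.
\end{claim}

\begin{proof}
The support of $\mu$ does not depend on $t>0$. Differentiating gives
\[
\frac{dI}{dt}=\sum_ex_e\sum_{R:\,R\cap e=\emptyset}\pi(R)f(R)\log\frac{f(R\cup e)}{f(R)}-\rho'(t)\sum_v\Big(\frac{\bP(v\in R_t)}{\rho}-\frac{\bP(v\notin R_t)}{p}\Big),
\]
where terms with $f(R)=0$ are zero. The second sum is $O(\delta n)$ by Lemma~\ref{lem:greedy}. Since $\log z\le2(\sqrt z-1)$, we have
\[
f(R)\log\frac{f(R\cup e)}{f(R)}\le f(R\cup e)-f(R)-\big(g(R\cup e)-g(R)\big)^2,
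\]
and this also holds when $f(R)=0$. Finally, by Lemma~\ref{lem:greedy},
\[
\sum_{R:\,R\cap e=\emptyset}\pi(R)\big(f(R\cup e)-f(R)\big)=(p/\rho)^k\,\bP(e\subseteq R_t)-\bP(e\cap R_t=\emptyset)=O(\delta).
\]
As $\sum_ex_e=n/k$, the claim follows.
\end{proof}

\subsection{Strong noise removes almost all the relative entropy}

\begin{claim}\label{claim:strong}
For $0<s\le1/2$, we have $I_s=O(\sqrt\delta\,s^{-k}n)$.
\end{claim}

\begin{proof}
For a function $\phi$ on subsets of $V$, write $\partial_v\phi(Y)=\phi(Y+v)-\phi(Y-v)$. We show that if $|\partial_v\phi|\le1$ for all $v$, then
\begin{equation}\label{eq:transport}
|\E_{\mu T_s}\phi-\E_\pi\phi|=O(\sqrt\delta\,s^{1-k}n).
\end{equation}
The claim then follows from \eqref{eq:lipschitz}, because $I_s=\E_{\mu T_s}\log f_s$ and $\E_\pi\log f_s\le0$.

We use Lindeberg's replacement method. For $u\in[0,t]$, let $Q_u$ be the kernel that adds each missing vertex independently with probability $1-p(t)/p(u)$ and then applies $T_s$. Let $\Phi_u(R)=\sum_YQ_u(R,Y)\phi(Y)$. Then $\E\Phi_0(R_0)=\E_\pi\phi$ and $\E\Phi_t(R_t)=\E_{\mu T_s}\phi$. Since $p'/p=-p^{k-1}$, we have $\frac{\partial}{\partial u}\Phi_u(R)=-p(u)^{k-1}\sum_{v\notin R}\partial_v\Phi_u(R)$.

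Fix an order on $V$, and let $e_{<v}$ be the set of vertices of $e$ that precede $v$. If $e\cap R=\emptyset$, then $\Phi_u(R\cup e)-\Phi_u(R)=\sum_{v\in e}\partial_v\Phi_u(R\cup e_{<v})$. Hence, writing $R=R_u$ and $\chi_e=\one\{(e-v)\cap R=\emptyset\}$,
\begin{equation}\label{eq:lindeberg}
\frac d{du}\E\Phi_u(R_u)=\sum_v\E\Big[\one\{v\notin R\}\Big(\sum_{e\ni v}x_e\chi_e\,\partial_v\Phi_u(R\cup e_{<v})-p(u)^{k-1}\partial_v\Phi_u(R)\Big)\Big].
\end{equation}
Let $Y$ be sampled from $Q_u(R,\cdot)$, and let $Q$ be the kernel by which $Q_u$ acts on one coordinate. Put $\kappa=Q(1,1)-Q(0,1)$ and
\[
\Lambda_e=\prod_{w\in e_{<v}}\frac{Q(1,\one_Y(w))}{Q(0,\one_Y(w))}=O(s^{1-k}).
\]
Then $\partial_v\Phi_u(R)=\kappa\,\E[\partial_v\phi(Y)\mid R]$. If $\chi_e=1$, then also $\partial_v\Phi_u(R\cup e_{<v})=\kappa\,\E[\partial_v\phi(Y)\Lambda_e\mid R]$. So the term for $v$ in \eqref{eq:lindeberg} has absolute value at most $\E\big|\sum_{e\ni v}x_e\chi_e\Lambda_e-p(u)^{k-1}\big|$.

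Membership in $R$ and $Y$ is a locally independent labelling, by Lemma~\ref{lem:greedy}. Under independent labels, $\chi_e\Lambda_e$ has mean $p(u)^{k-1}$. So Observation~\ref{obs:local} bounds each term by $O(\sqrt\delta\,s^{1-k})$. Integrating over $u$ proves \eqref{eq:transport}.
\end{proof}

\subsection{A tree of edges}

Let $b=1$ if $k$ is even, and $b=2$ if $k$ is odd. We define a $k$-graph $\cT$ whose edges form a complete $b$-ary tree with levels $1,\dots,d$. Each edge has an \emph{entry} vertex. The entry of the top edge is denoted by $o$. Each edge at a level smaller than $d$ has $b$ children, whose entries are $b$ distinct vertices of it other than its own entry; we call these vertices \emph{joints}. There are no other intersections between edges. The vertices other than $o$ and the joints are called \emph{outer}.

Partition the outer vertices into sets $O_0$ and $O_1$, as evenly as possible within each edge. A leaf edge has $k-1$ outer vertices, and any other edge has $k-1-b$, which is even. So, for $r\in\{0,1\}$ and every edge $\tau$,
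\begin{equation}\label{eq:halves}
|O_r\cap\tau|\le h+\frac1b\ \text{ if $\tau$ is a leaf},\qquad|O_r\cap\tau|\le h-1+\frac1b\ \text{ otherwise}.
\end{equation}

The \emph{weight} of a map $\varphi:V(\cT)\to V$ is $x(\varphi)=\prod_{\tau\in\cT}x_{\varphi(\tau)}/(k-1)!$, where sets with fewer than $k$ elements have weight $0$. For every $c\in V$, this is a probability distribution on the maps with $\varphi(o)=c$. It is generated edge by edge, and each new vertex receives any given image with probability at most $\delta$. This gives the first of the following facts. The second follows by generating $\varphi$ starting from $\tau$.
\begin{enumerate}[label=\rm(T\arabic*)]
\item\label{T1} Among the maps with $\varphi(o)=c$, those that are not injective have weight $O(\delta)$, as do those that send some vertex other than $o$ to a given vertex.
\item\label{T2} For every $\tau\in\cT$ and every $k$-set $e$, the maps with $\varphi(\tau)=e$ have total weight $kx_e$.
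\end{enumerate}

\begin{claim}\label{claim:tree}
Let $r\in\{0,1\}$ and $J\subseteq O_r$. The maps with prescribed values on $J+o$ have total weight at most $\eps^{|J|}$.
\end{claim}

\begin{proof}
Call an edge \emph{saturated} if it is a leaf with more than $h$ vertices in $J$, or if it is not a leaf, meets $J$, and all its children are saturated. Each joint lies in a parent edge and a child edge. We say that it is \emph{owned} by the child if the child is saturated, and by the parent otherwise. A vertex of an edge $\tau$ is \emph{fixed for $\tau$} if it lies in $J+o$ or is a joint owned by the other edge.

A saturated leaf has at least two fixed vertices, since $h\ge1$. So does any other saturated edge, namely a vertex of $J$ and a joint. The entry of an unsaturated edge is fixed for it, and such an edge has a second fixed vertex if it meets $J$ or has a saturated child. Let $\mathcal M$ be the set of edges that meet $J$ or have a saturated child, and let $m=|\mathcal M|$. Then every edge has a fixed vertex, and every edge of $\mathcal M$ has at least two.

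Summing $x_{\varphi(\tau)}/(k-1)!$ over the images of the vertices that are not fixed for $\tau$ gives at most $1$, and at most $\delta$ if $\tau\in\mathcal M$. As the edges form a tree, we can order them so that the owner of each joint comes after the other edge containing it. Performing the sums in this order shows that the total weight is at most $\delta^m$.

It remains to compare $m$ with $|J|$. Define the \emph{excess} of $\tau\in\mathcal M$ to be $|J\cap\tau|-h$, so that the total excess is $|J|-hm$. By \eqref{eq:halves} and induction, a saturated edge and its descendants together have excess at most $1/b$. Now group each unsaturated edge $\tau\in\mathcal M$ with its saturated children and their descendants. We check that this group has excess at most $0$.
\begin{itemize}
\item If $\tau$ is a leaf, this holds by the definition of saturation.
\item If $\tau$ is not a leaf and meets $J$, then it has at most $b-1$ saturated children. So the excess is at most $(1/b-1)+(b-1)/b=0$.
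\item If $\tau$ misses $J$, then the excess is at most $-h+1\le0$.
\end{itemize}
Thus $|J|\le hm$ unless the top edge is saturated. In that case $m\ge d$ and $|J|\le hm+1$. In both cases $|J|\le(h+1/d)m$, so $\delta^m\le\eps^{|J|}$.
\end{proof}

\subsection{Comparing vertices with edges}

\begin{claim}\label{claim:compare}
For $\eps\le s\le1/2$, we have $\cV_s=O(\cD+\eps n/s)$.
\end{claim}

\begin{proof}
Let $\omega_0$ be the set of outer vertices of the edges of $\cT$ at even levels. Let $\omega_1$ consist of $o$ and the outer vertices of the edges at odd levels. Edges whose levels have the same parity are disjoint, and each joint lies in one edge of each parity. Hence:
\begin{enumerate}[label=\rm(T\arabic*),start=3]
\item\label{T3} We can pass from $\omega_0$ to $\omega_1$ by adding the edges at odd levels one at a time, and then deleting the edges at even levels one at a time. Each added edge is disjoint from the current set, and each deleted edge is contained in it.
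\end{enumerate}
The sets $\omega_0$ and $\omega_1-o$ differ exactly on $O_0\cup O_1$. So the set $\omega^*=\omega_0\triangle O_0$ differs from $\omega_r-o$ exactly on $O_r$, for both $r\in\{0,1\}$.

Fix $c\in V$. Let $\Pi$ be the law of a pair $(R,Y)$ of subsets of $V-c$, where $R$ is sampled from $\pi$ and $Y$ is obtained from $R$ by $T_s$. Put $f^0(R)=f(R)$ and $f^1(R)=f(R+c)$, and let $F_r(Y)=\E_\Pi[f^r(R)\mid Y]$. Both $f_s(Y)$ and $f_s(Y+c)$ are convex combinations of $F_0(Y)$ and $F_1(Y)$. So the term for $c$ in $\cV_s$ is at most $\E_\Pi(\sqrt{F_1}-\sqrt{F_0})^2$.

In the rest of the proof, $\varphi$ ranges over injective maps with $\varphi(o)=c$, and $Z_\varphi=\varphi(V(\cT)-o)$. Let $\cE_r^\varphi$ be the event that
\[
R\cap Z_\varphi=\varphi(\omega_r-o)\qquad\text{and}\qquad Y\cap Z_\varphi=\varphi(\omega^*).
\]
Its probability $\kappa_r=\Pi(\cE_r^\varphi)$ does not depend on $\varphi$, and $\kappa_r=\Theta(s^{|O_r|})$. Define
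\[
N_r=\sum_\varphi x(\varphi)\frac{\one\{\cE_r^\varphi\}}{\kappa_r}\qquad\text{and}\qquad\widetilde F_r(Y)=\E_\Pi[N_rf^r(R)\mid Y].
\]

We first show that $\widetilde F_r$ is close to $F_r$. Let $\Pi'$ be the law of $(R,Y)$ when $R=R_t-c$ and $Y$ is obtained from $R$ by $T_s$. Its density with respect to $\Pi$ is $pf^0+\rho f^1$. By the triangle inequality in $L^2$, applied conditionally on $Y$,
\begin{equation}\label{eq:tilde}
\E_\Pi\Big(\sqrt{\widetilde F_r}-\sqrt{F_r}\Big)^2\le\E_\Pi\big[f^r(R)(\sqrt{N_r}-1)^2\big]=O\big(\E_{\Pi'}(N_r-1)^2\big).
\end{equation}
Lemma~\ref{lem:greedy} gives $\Pi'(\cE_r^\varphi)=(1+O(\delta))\kappa_r$, because the noise contributes the same factor under $\Pi$ and $\Pi'$. So $\E_{\Pi'}N_r=1+O(\delta)$, by~\ref{T1}. Similarly, if $Z_\varphi$ and $Z_\psi$ are disjoint, then $\Pi'(\cE_r^\varphi\cap\cE_r^\psi)=(1+O(\delta))\kappa_r^2$.

For any two maps $\varphi$ and $\psi$, the two events together require the noise to change every vertex of $\varphi(O_r)\cup\psi(O_r)$. Therefore
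\[
\Pi'(\cE_r^\varphi\cap\cE_r^\psi)=O\big(\kappa_r^2s^{-|J|}\big),\qquad\text{where }J=\{w\in O_r:\psi(w)\in\varphi(O_r)\}.
\]
For a fixed $\varphi$, the maps $\psi$ with $Z_\psi\cap Z_\varphi\ne\emptyset$ have weight $O(\delta)$ by~\ref{T1}. Those giving a particular non-empty set $J$ have weight $O(\eps^{|J|})$ by Claim~\ref{claim:tree}. Hence
\begin{equation}\label{eq:second}
\E_{\Pi'}(N_r-1)^2=O\Big(\delta+\sum_{\emptyset\ne J\subseteq O_r}(\eps/s)^{|J|}\Big)=O(\eps/s).
\end{equation}

We now compare $\widetilde F_0$ with $\widetilde F_1$. For a subset $B$ of $V\setminus(Z_\varphi+c)$, put
\[
\nu(\varphi,B,Y)=x(\varphi)\,\one\{Y\cap Z_\varphi=\varphi(\omega^*)\}\,\Pi_{\rm out}(B,Y\setminus Z_\varphi),
\]
where $\Pi_{\rm out}$ is the marginal of $\Pi$ on $V\setminus(Z_\varphi+c)$. Since $\Pi$ is a product measure, the factor $\kappa_r$ cancels, and
\[
\pi(Y)\widetilde F_r(Y)=\sum_{\varphi,B}\nu(\varphi,B,Y)\,f(B\cup\varphi(\omega_r)).
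\]
Here $\pi(Y)$ is taken on $V-c$. The crucial point is that $\nu$ does not depend on $r$. Moreover, $\sum_Y\nu(\varphi,B,Y)$ is $x(\varphi)$ times the probability of $B$ under $\pi$ on $V\setminus(Z_\varphi+c)$. By the triangle inequality in $L^2$ again,
\[
\E_\Pi\Big(\sqrt{\widetilde F_1}-\sqrt{\widetilde F_0}\Big)^2\le\sum_\varphi x(\varphi)\,\E_{B\sim\pi}\big(g(B\cup\varphi(\omega_1))-g(B\cup\varphi(\omega_0))\big)^2.
\]
Write the difference on the right as a telescoping sum along the sequence in~\ref{T3}, and apply Cauchy--Schwarz. Every subset of $Z_\varphi+c$ has probability $\Omega(1)$ under $\pi$. So the right-hand side is $O\big(\sum_\varphi x(\varphi)\sum_{\tau\in\cT}\cD_{\varphi(\tau)}\big)$, and by~\ref{T2} its sum over $c$ is $O(\cD)$. Together with \eqref{eq:tilde} and \eqref{eq:second}, this proves the claim.
\end{proof}

\subsection{Completing the proof of Lemma~\ref{lem:entropy}}

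Let $\ell=\log(1/\delta)$ and $s_0=\ell^{-3}$. We bound $I$ by following $I_s$ from $s=0$ to $s=s_0$.

Write $I$ as $\E\log(1/\pi(R_t))$ minus the Shannon entropy of $R_t$. Applying $T_\eps$ changes the first term by $O(\eps n)$ and increases the entropy by at most $O(\eps\ell n)$. Hence $I\le I_\eps+O(\eps\ell n)$. Next, differentiating in $s$ gives
\[
-\frac{dI_s}{ds}=\frac{\rho p}{1-s}\sum_c\E_{Y\sim\pi}\Big[\big(f_s(Y+c)-f_s(Y-c)\big)\log\frac{f_s(Y+c)}{f_s(Y-c)}\Big].
\]
For $y,z>0$ we have $(y-z)\log(y/z)=O(1+|\log(y/z)|)\cdot(\sqrt y-\sqrt z)^2$. So \eqref{eq:lipschitz} gives $-dI_s/ds=O(\ell\,\cV_s)$ for $\eps\le s\le s_0$. By Claims~\ref{claim:strong} and~\ref{claim:compare}, and since $\sqrt\delta\le\eps$,
\[
I\le I_{s_0}+O(\eps\ell n)+O(\ell)\int_\eps^{s_0}\Big(\cD+\frac{\eps n}s\Big)ds=O(\eps\ell^{3k}n)+O(\ell^{-2}\cD).
\]
Combining this with Claim~\ref{claim:dissipation}, we find constants $c_1,c_2>0$ such that
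\[
\frac{dI}{dt}\le-c_1\ell^2\big(I-c_2\eps\ell^{3k}n\big)\qquad\text{for }t_0/2\le t\le t_0.
\]
At time $t_0/2$ we have $I\le\max_R\log(1/\pi(R))=O(n)$. So at time $t_0$ we have $I\le c_2\eps\ell^{3k}n+O(n)e^{-c_1\ell^2t_0/2}$. This is at most $\delta^\alpha n$, since $\beta>\alpha$. \qed

\section{Absorbing the uncovered vertices}\label{sec:absorb}

From now on, $\rho=\rho(t_0)$.

\subsection{Constructing absorbers}

The next lemma turns an entropy bound into an absorbing property. Its proof combines resampling from a posterior distribution with a one-sided version of Marton's coupling~\cite{Marton}.

\begin{lemma}\label{lem:absorber}
Let $\rho<\rho'\le1/2$ and $0<\theta\le a\le1/4$ satisfy $\rho'(1-a)=\rho+\theta$. Let $R$ be a random subset of a finite set, with law $\mu$. Obtain $G$ from $R$ by adding each missing element independently with probability $(\rho'-\rho)/(1-\rho)$. Obtain $G'$ from $G$ by deleting each element independently with probability $a$. Then $G'$ can be coupled with a set $R'$ with law $\mu$ so that
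\[
\E|R'\setminus G'|\le\frac{10a}\theta\KL(\mu\,\|\,\pi_\rho).
\]
\end{lemma}

\begin{proof}
Define $s$ by $(1-s)^2=1-(a+\theta)/(1-\rho)$. Then $\theta/(1-\rho)\le s\le4a$. For a set $Y$, let $\tau_v(Y)$ be the probability that $v$ belongs to a sample from $T_s(Y,\cdot)$. Then $\min\{\tau_v,1-\tau_v\}\le s$ and $\tau_v+\theta\le1$.

Consider the kernel that first applies $T_s$ to obtain $Y$, and then includes each $v$ independently with probability $\tau_v(Y)+\theta$. It acts independently on the coordinates, keeps each element with probability $1-a$, and maps $\pi_\rho$ to $\pi_{\rho+\theta}$. These properties determine it, and they are shared by the kernel that takes $R$ to $G'$. So we may generate $G'$ in this way from a set $Y$ with law $\mu T_s$.

Let $f=\mu/\pi_\rho$. Given $Y$, let $R'$ have the distribution $T_s(Y,R')f(R')/f_s(Y)$. By reversibility, $R'$ has law $\mu$. Order the elements, and let $p_v$ be the probability that $v\in R'$, given $Y$ and the earlier coordinates of $R'$. The chain rule gives
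\[
\sum_v\E\kl(p_v\,\|\,\tau_v)=\E\log\frac{f(R')}{f_s(Y)}=\KL(\mu\,\|\,\pi_\rho)-\KL(\mu T_s\,\|\,\pi_\rho)\le\KL(\mu\,\|\,\pi_\rho).
\]
Using independent uniform variables $\xi_v\in[0,1]$, put $v$ in $R'$ if $\xi_v<p_v$, and in $G'$ if $\xi_v<\tau_v+\theta$. Both sets then have the required laws, and $\bP(v\in R'\setminus G')=\E\max\{p_v-\tau_v-\theta,0\}$. If $p_v-\tau_v>\theta$, then \eqref{eq:kl} gives
\[
p_v-\tau_v\le\frac{2(s+\theta)}\theta\kl(p_v\,\|\,\tau_v)\le\frac{10a}\theta\kl(p_v\,\|\,\tau_v).
\]
Summing over $v$ proves the lemma.
\end{proof}

\subsection{Evenly distributed matchings}

Fix $0<\gamma<\beta<\alpha_k$, and let $\eta=\delta^{\beta-\gamma}$, so that $\sqrt\delta\le\eta$. For a random vector $Z\in\mathbb R^V$, define
\[
\|Z\|_*=\sup_P\frac1n\,\E\|PZ\|_1,
\]
where $P$ ranges over deterministic $V\times V$ matrices with entries in $[0,\delta]$ whose row and column sums are at most $1$. This is a seminorm, and $\|Z\|_*\le\E\|Z\|_1/n$. By Observation~\ref{obs:local}, if membership in a random set $S$ is a locally independent labelling with density $\sigma$, then
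\begin{equation}\label{eq:flat}
\|\one_S-\sigma\|_*=O(\sqrt\delta).
\end{equation}

For $0<q\le1$ and $A\ge1$, let $\cP(q,A)$ be the following statement.
\begin{quote}
Every regular $(\delta/A)$-spread weighting $x$ has a random matching $M$ such that $\bP(e\in M)\le Ax_e$ for all $e$, and $\|\one_{V(M)}-(1-q)\|_*\le A\eta$.
\end{quote}
Our second key lemma reduces $q$ at the cost of multiplying $A$ by a constant.

\begin{lemma}\label{lem:step}
There are constants $K\ge1$ and $q_0>0$ such that the following hold whenever $\delta$ is sufficiently small and $\cP(q,A)$ is true.
\begin{enumerate}[label=\rm(\roman*)]
\item $\cP((1-\rho)q,KA)$ is true.
\item If $q\le q_0$, then $\cP(q',KA)$ is true for some $0<q'\le2q\max\{\sqrt q,\delta^\gamma\}$.
\end{enumerate}
\end{lemma}

We prove both parts together in the rest of this section. The implicit constants do not depend on $q$, $A$ or $K$.

Let $x$ be a regular $\delta/(KA)$-spread weighting on $V$. We may assume that $n$ is as large as we like in terms of $\delta$ and $A$. Indeed, given a suitable random matching for a disjoint union of copies of $x$, we can restrict it to a uniformly random copy. This preserves both conclusions, as one sees by using block-diagonal matrices.

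In case (i), let $\rho'=\rho$. In case (ii), let $\theta=q\max\{\sqrt q,\delta^\gamma\}$, and choose $\rho'\in(\rho,2\rho)$ such that
\begin{equation}\label{eq:parameters}
\rho'e^{-\lambda}=\rho+\theta,\qquad\text{where }\lambda=\frac{(k-1)q(1-\rho')}{\rho'}.
\end{equation}
For small $q_0$, this is possible by the intermediate value theorem, and $a=1-e^{-\lambda}$ satisfies $\theta\le a\le1/4$ and $a=O(q)$. In both cases, put $g_0=1-\rho'$ and $g=\rho'/(k-1)$.

\subsection{Reserving absorbers and covering the other vertices}

Assign each vertex independently and uniformly to one of the sets $V_1,\dots,V_{k-1}$. For $1\le i\le k-1$, let $y^i=(k-1)^{k-1}x[V_i]$. Let $x^i$ be the regular weighting on $V_i$ obtained from $y^i$ by Lemma~\ref{lem:regularise}, with $\xi=\sqrt\delta$ and $\Delta=\delta/(2A)$. This choice of $\Delta$ is valid if $K$ is large. Independently for each $i$, run the greedy process for $x^i$ until time $t_0$, obtaining a matching $M_i$ with vertex set $R_i$. Form $G_i$ by adding each vertex of $V_i\setminus R_i$ to $R_i$ independently with probability $(\rho'-\rho)/(1-\rho)$. Let
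\[
G_0=V\setminus(G_1\cup\dots\cup G_{k-1}).
\]

By Lemma~\ref{lem:greedy}, applied given the partition, membership in all these sets is a locally independent labelling. In it, $G_0$ has density $g_0$ and the other sets $G_i$ have density $g$. By Chebyshev's inequality, with probability $1-O(\delta)$ all of $V_1,\dots,V_{k-1},G_0$ have at least $n/(2k)$ vertices. If this fails, we stop and output the empty matching. This adds $O(\delta)$ per vertex to the errors below, and we ignore it.

Let $y^0=g_0^{1-k}x[G_0]$, and obtain $x^0$ from $y^0$ by Lemma~\ref{lem:regularise} in the same way. By Observation~\ref{obs:local}, $\E\sum_v|y^i(v)-1|=O(\sqrt\delta\,n)$ for $0\le i\le k-1$, where the sum is over the vertex set of $y^i$. Thus each $x^i$ is the sum of a weighting bounded by $O(1)\cdot x$ and a weighting $z^i$ of expected total weight $O(\sqrt\delta\,n)$. Whenever we choose a matching of $x^i$, we declare each of its edges $e$ to be \emph{artificial} with probability $z^i_e/x^i_e$. Artificial edges will be deleted at the end.

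Condition on all the choices so far. As $x^0$ is regular and $(\delta/A)$-spread, $\cP(q,A)$ gives a random matching $M_0$ of $x^0$. Let $U=G_0\setminus V(M_0)$. Suppose that $P$ is a non-negative $V\times V$ matrix with entries $O(\delta)$ and with row and column sums $O(1)$, which may depend on $G_0,\dots,G_{k-1}$. Scaling $P$ and splitting its rows into $O(1)$ blocks of size at most $|G_0|$, we obtain
\begin{equation}\label{eq:U}
\E\|P(\one_U-q\one_{G_0})\|_1=O(A\eta n).
\end{equation}
Together with \eqref{eq:flat}, this gives
\begin{equation}\label{eq:Uflat}
\|\one_U-qg_0\|_*=O(A\eta).
\end{equation}

In case (i), the matching $M_0\cup M_1\cup\dots\cup M_{k-1}$ misses exactly $U$, and the expected number of artificial edges in it is $O(A\sqrt\delta\,n)$. After we delete them, each edge $e$ is present with probability $O(Ax_e)$. So \eqref{eq:Uflat} proves (i), provided that $K$ is large. From now on we are in case (ii).

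\subsection{Covering $U$ with edges that meet every absorber}

Call a $k$-set \emph{transversal} if it has one vertex in each of $G_0,\dots,G_{k-1}$. Let $w_v$ be the total weight under $x$ of the transversal sets containing $v$, and put $w=(k-1)!\,g^{k-1}$. By Observation~\ref{obs:local},
\begin{equation}\label{eq:loads}
\E\sum_{u\in G_0}|w_u-w|+\E\sum_{v\notin G_0}\Big|w_v-\frac{wg_0}g\Big|=O(\sqrt\delta\,n).
\end{equation}
For a transversal set $e$ whose vertex in $G_0$ is $u$, let $r_e=x_e/\max\{w,w_u\}$. Each $u\in U$ now independently chooses at most one transversal set $e\ni u$, choosing $e$ with probability $r_e$. Let $M^*$ consist of the chosen sets that are disjoint from all other chosen sets.

For $v\notin G_0$ and $u\in G_0$, let $P_{vu}$ be the sum of $r_e$ over transversal sets $e$ containing $u$ and $v$, and let $\lambda_v=\sum_{u\in U}P_{vu}$. Then $P_{vu}=O(\delta)$ and $\lambda_v=O(1)$. By \eqref{eq:loads}, we have $\E\sum_e|r_e-x_e/w|=O(\sqrt\delta\,n)$, where the sum is over transversal sets. Since $\lambda=qg_0/g$, it follows from \eqref{eq:U} and \eqref{eq:loads} that
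\begin{equation}\label{eq:lambda}
\E\sum_{v\notin G_0}|\lambda_v-\lambda|=O(A\eta n)\qquad\text{and}\qquad\E\sum_{u\in G_0}\Big|1-\sum_{e\ni u}r_e\Big|=O(\sqrt\delta\,n).
\end{equation}

\begin{claim}\label{claim:Mstar}
Let $\sigma=e^{-(k-1)\lambda}$. Then $\|\one_{V(M^*)}-\sigma(qg_0+\lambda\rho')\|_*=O(A\eta)$.
\end{claim}

\begin{proof}
Condition on everything up to and including $U$. Let $e$ be a transversal set containing $u\in U$. Each $u'\in U-u$ chooses a set that meets $e$ with probability $O(\delta)$, and these probabilities add up to $\sum_{v\in e-u}\lambda_v+O(\delta)$. Hence
\[
\bP(e\in M^*)=r_e\Big(\sigma+O\Big(\delta+\sum_{v\in e-u}|\lambda_v-\lambda|\Big)\Big).
\]
Let $Z$ be the conditional expectation of $\one_{V(M^*)}$. Summing over $e$, and using \eqref{eq:lambda} and $\lambda_v=O(1)$, we get
\[
\E\big\|Z-\sigma(\one_U+\lambda\one_{V\setminus G_0})\big\|_1=O(A\eta n).
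\]
By \eqref{eq:flat} and \eqref{eq:Uflat}, it remains to show that $\|\one_{V(M^*)}-Z\|_*=O(\sqrt\delta)$.

Let $\phi$ be a row of a matrix in the definition of $\|\cdot\|_*$, and write $\phi(e)=\sum_{v\in e}\phi_v$. Resampling the choice of one vertex $u$ changes $M^*$ in at most $2k$ edges. Each of them is the old or new choice of $u$, or is the choice of another vertex and meets one of these two. So, by the Efron--Stein inequality, the conditional variance of $\sum_{e\in M^*}\phi(e)$ is
\[
O\Big(\sum_er_e\,\phi(e)^2\Big(1+\sum_{v\in e\setminus G_0}\lambda_v\Big)\Big)=O\Big(\sum_v\phi_v^2\Big)=O(\delta).
\]
This proves the claim.
\end{proof}

\subsection{Rematching the absorbers and completing the proof of Lemma~\ref{lem:step}}

Fix $1\le i\le k-1$, and let $\widehat S_i$ be the set of vertices of $G_i$ that lie in a chosen transversal set. Each $u\in U$ contributes at most one vertex to $\widehat S_i$. So we can apply Lemma~\ref{lem:poisson}, conditionally on everything up to and including $U$. It gives a set $S_i$ that contains each vertex of $G_i$ independently with probability $a$. By \eqref{eq:lambda}, we have $\E|\widehat S_i\triangle S_i|=O(A\eta n)$.

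Now condition only on $V_1,\dots,V_{k-1}$. Then $G_i\setminus S_i$ is distributed as the set $G'$ in Lemma~\ref{lem:absorber}, where $\mu$ is the law of $R_i$. By \eqref{eq:parameters}, that lemma applies, and Lemma~\ref{lem:entropy} gives $\KL(\mu\,\|\,\pi_\rho)\le\delta^\beta n$. So we can sample a set $R_i'$ with law $\mu$ such that
\[
\E|R_i'\setminus(G_i\setminus S_i)|=O(a\delta^\beta n/\theta)=O(\eta n).
\]
Given $R_i'$, sample a matching $M_i'$ with vertex set $R_i'$, so that $M_i'$ has the same conditional law as $M_i$. We carry out this construction for each $i$ separately. Nothing is needed about the joint distribution for different $i$.

Let $M$ be obtained from $M_0\cup M^*\cup M_1'\cup\dots\cup M_{k-1}'$ by deleting all artificial edges and, for each $i$, all edges of $M_i'$ that are not contained in $G_i\setminus\widehat S_i$. Then $M$ is a matching, the expected number of deleted edges is $O(A\eta n)$, and $\bP(e\in M)=O(Ax_e)$ for every $e$.

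By \eqref{eq:flat} and \eqref{eq:Uflat}, we have $\|\one_{V(M_0)}-(1-q)g_0\|_*=O(A\eta)$. By Lemma~\ref{lem:greedy} and \eqref{eq:flat}, we have $\|\one_{R_i'}-\rho/(k-1)\|_*=O(\sqrt\delta)$ for each $i$. Together with Claim~\ref{claim:Mstar}, this gives $\|\one_{V(M)}-(1-q')\|_*=O(A\eta)$, where
\[
q'=1-(1-q)g_0-\sigma(qg_0+\lambda\rho')-\rho=\theta+qg_0(1-\sigma)+\rho'(a-\sigma\lambda).
\]
The second equality uses \eqref{eq:parameters}. The last two terms are non-negative and $O(q^2)$, while $\theta\ge q^{3/2}$. So $\theta\le q'\le2\theta$ if $q_0$ is small. Taking $K$ large proves (ii). \qed

\section{Rounding fractional matchings}\label{sec:proof}

We first treat perfect fractional matchings.

\begin{theorem}\label{thm:regular}
Let $0<\alpha<\alpha_k$ and let $\Delta$ be sufficiently small. Every regular $\Delta$-spread weighting on $n$ vertices has a matching that misses at most $\Delta^\alpha n$ vertices.
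\end{theorem}

\begin{proof}
Choose $\beta<\alpha_k$ and $0<\gamma<\beta/2$ with $(1-\gamma)(\beta-2\gamma)\ge\alpha$, and let $\delta=\Delta^{1-\gamma}$. The empty matching shows that $\cP(1,1)$ is true. We may assume that $q_0\le1/16$ in Lemma~\ref{lem:step}. After $O(1)$ applications of part (i), we have $q\le q_0$. Each application of part (ii) then replaces $q$ by at most $\max\{q^{5/4},2\delta^\gamma q\}$. So after $O(\log\log(1/\delta))$ applications we obtain $\cP(q,A)$ with $q\le\eta$ and $A=(\log(1/\delta))^{O(1)}$.

As $\Delta\le\delta/A$, this statement applies to the given weighting $x$. We have $1/n\le\delta$, because $\sum_{u\ne v}x(u,v)=k-1$ for every vertex $v$. So we may take the matrix with all entries $1/n$ in the definition of $\|\cdot\|_*$. This shows that the expected number of uncovered vertices is at most $(q+A\eta)n\le\delta^{\beta-2\gamma}n\le\Delta^\alpha n$.
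\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fractional}]
Discard the vertices with $x(v)=0$. We first reduce to the case where $x(v)\ge1/2$ for all $v$. Let $m_v=\lfloor1/x(v)\rfloor$, and take a copy of $x$ for each $\omega\in\prod_v\{1,\dots,m_v\}$. Identify two copies of a vertex $v$ whenever their indices differ only in coordinate $v$. Each new vertex has total weight $m_vx(v)\in(1/2,1]$. Any two new vertices lie together in at most one copy, so the new weighting is $\delta$-spread. A matching of the new weighting splits into one matching in each copy. So, by averaging, it suffices to prove the theorem for the new weighting.

By taking disjoint copies, we may also assume that $n$ is large in terms of $\delta$. Multiply $x$ by a number between $1-2\delta$ and $1-\delta$, chosen so that $\Sigma=\sum_v(1-x(v))$ is an integer. Then $\Sigma\ge\delta n/2\ge1/\delta$ and $n\le3k\sum_ex_e$. Add a set $W$ of $(k-1)\Sigma$ new vertices. For each $v\in V$, distribute the weight $1-x(v)$ evenly over the sets consisting of $v$ and $k-1$ vertices of $W$. The resulting weighting is regular and has at most $kn$ vertices. It is $\delta$-spread, because each pair meeting $W$ has weight at most $1/\Sigma$.

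Apply Theorem~\ref{thm:regular} with an exponent $\alpha'\in(\alpha,\alpha_k)$. At most $\Sigma$ edges of the resulting matching meet $W$, and each of them covers one vertex of $V$. So the other edges cover at least
\[
n-\Sigma-k\delta^{\alpha'}n\ge\big(1-3k\delta^{\alpha'}\big)\,k\sum_ex_e
\]
vertices. As $(1-2\delta)(1-3k\delta^{\alpha'})\ge1-\delta^\alpha$, the theorem follows.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Problem~\ref{prob:AKS} remains open, and further progress for large $k$ is tied to coding theory. Suppose that Theorem~\ref{thm:fractional} holds with some exponent $\alpha\le1/2$. Let $H$ be a $D$-regular linear $k$-graph of order $n$, and let $S$ be a uniformly random set of vertices. Give each edge inside $S$ the weight $2^{k-1}/D$, and scale down at overloaded vertices as in Lemma~\ref{lem:regularise}. By Observation~\ref{obs:local}, with probability at least $1/2$ this gives an $O(1/D)$-spread fractional matching of size $|S|/k-O(nD^{-1/2})$. So at least half of all sets $S$ are within distance $r=O(nD^{-\alpha})$ of a matchable set. If the edges span a subspace of $\mathbb F_2^V$ of codimension $m$, it follows that $2^m\le2\sum_{j\le r}\binom nj$. Thus the binary code whose parity checks are the edges of $H$ has rate at most $D^{-\alpha+o(1)}$. For $k\ge7$, we know of no bound on this rate with an exponent larger than $2/(k-2)$; compare the bounds for locally decodable and locally correctable codes in~\cite{KdW,AG}.

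The restriction $\alpha<1/2$, which matters only for $k\in\{4,5\}$, has a different source. It comes from the random fluctuations of order $\sqrt\delta$ in Claim~\ref{claim:strong} and in Section~\ref{sec:absorb}, which we discard rather than correct. The proof of Claim~\ref{claim:compare} does not need it. This suggests the following question. A positive answer would determine the exponent in Problem~\ref{prob:AKS} for $k=4$.

\begin{qn}
Does Theorem~\ref{thm:main} hold for all $\alpha<2/(k-2)$ when $k\in\{4,5\}$?
\end{qn}

Our entropy bound controls the total number of uncovered vertices, but not the probability that a given vertex is uncovered. A bound of the latter kind would be useful for edge-colouring.

\begin{qn}
Can the edges of every linear $k$-graph of maximum degree $D$ be partitioned into $D+D^{1-\alpha_k+o(1)}$ matchings?
\end{qn}

Finally, the coupling in Lemma~\ref{lem:absorber} samples from a posterior distribution on matchable sets, and we do not know how to do this efficiently. It would be interesting to decide whether matchings as large as those in Theorem~\ref{thm:main} can be found in polynomial time.

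\begin{thebibliography}{99}
\bibitem{AKS} N.~Alon, J.-H.~Kim and J.~Spencer. Nearly perfect matchings in regular simple hypergraphs. \emph{Israel J. Math.}, 100:171--187, 1997.
\bibitem{AG} O.~Alrabiah and V.~Guruswami. Near-tight bounds for 3-query locally correctable binary linear codes via rainbow cycles. In \emph{Proceedings of FOCS}, 2024.
\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{FR} P.~Frankl and V.~R\"odl. Near perfect coverings in graphs and hypergraphs. \emph{European J. Combin.}, 6:317--326, 1985.
\bibitem{GK} S.~Gould and T.~Kelly. Advancing the R\"odl nibble: new bounds on matchings and the list chromatic index of hypergraphs. arXiv:2511.11375, 2025.
\bibitem{GKM} V.~Guruswami, P.~K.~Kothari and P.~Manohar. Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random. In \emph{Proceedings of STOC}, 2022.
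\bibitem{Kahn} J.~Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. \emph{Random Structures Algorithms}, 8:149--157, 1996.
\bibitem{KKMO} D.~Y.~Kang, D.~K\"uhn, A.~Methuku and D.~Osthus. New bounds on the size of nearly perfect matchings in almost regular hypergraphs. \emph{J. London Math. Soc.}, 108:1701--1746, 2023.
\bibitem{Karp} R.~M.~Karp. Reducibility among combinatorial problems. In \emph{Complexity of Computer Computations}, pages 85--103. Plenum, 1972.
\bibitem{KPSY} P.~Keevash, A.~Pokrovskiy, B.~Sudakov and L.~Yepremyan. New bounds for Ryser's conjecture and related problems. \emph{Trans. Amer. Math. Soc. Ser. B}, 9:288--321, 2022.
\bibitem{KdW} I.~Kerenidis and R.~de~Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. \emph{J. Comput. System Sci.}, 69:395--420, 2004.
\bibitem{KKO} F.~Knox, D.~K\"uhn and D.~Osthus. Edge-disjoint Hamilton cycles in random graphs. \emph{Random Structures Algorithms}, 46:397--445, 2015.
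\bibitem{KR} A.~V.~Kostochka and V.~R\"odl. Partial Steiner systems and matchings in hypergraphs. \emph{Random Structures Algorithms}, 13:335--347, 1998.
\bibitem{KM} P.~K.~Kothari and P.~Manohar. An exponential lower bound for linear 3-query locally correctable codes. In \emph{Proceedings of STOC}, 2024.
\bibitem{KO} D.~K\"uhn and D.~Osthus. Packings in dense regular graphs. \emph{Combin. Probab. Comput.}, 14:325--337, 2005.
\bibitem{LMS} S.~Letzter, A.~Methuku and B.~Sudakov. Packing subgraphs in regular graphs. arXiv:2509.26180, 2025.
\bibitem{Marton} K.~Marton. A measure concentration inequality for contracting Markov chains. \emph{Geom. Funct. Anal.}, 6:556--571, 1996.
\bibitem{Rodl} V.~R\"odl. On a packing and covering problem. \emph{European J. Combin.}, 6:69--78, 1985.
\bibitem{Vu} V.~H.~Vu. New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help. \emph{Random Structures Algorithms}, 17:29--63, 2000.
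\end{thebibliography}

\end{document}
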